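# Symanzik's expansion and improvement for the lattice Gross–Neveu model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how the $O(n)$ Gross–Neveu model with Wilson fermions approaches its continuum limit on a two dimensional torus, for $n\ge3$ and a fixed small renormalized coupling. The lattice artifacts are shown to be of exact order $a\log^{\nu}(1/a)$, where $a$ is the mesh size and $\nu=\max\{0,(n-5)/(n-2)\}$. To every order in $a$ they are given by insertions of finitely many local operators in the continuum theory. A finite range modification of the action makes them smaller than any prescribed power of $a$. This proves Symanzik's conjecture, beyond perturbation theory, in a renormalizable and asymptotically free model.

## 1. Introduction

Let $n\ge3$ and $1/a$ be positive integers, and put $\Lambda_a:=a\mathbf Z^2\cap[0,1)^2$. We are concerned with the action
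$$\mathcal S_a(\psi)=a^2\sum_{x\in\Lambda_a}\Big\{\frac{1-\beta_z}{2}\,\bar\psi\Big(\gamma_\mu\nabla_\mu-\frac a2\Delta_a\Big)\psi-\frac{\beta_m}{a}\,\sigma-\frac{\beta_g}{2}\,\sigma^2\Big\},\qquad \sigma:=\tfrac12\bar\psi\psi. \tag{1.1}$$
The Grassmann field $\psi$ has two spin components and $n$ flavours, and is antiperiodic in both directions. The operators $\nabla_\mu$ and $\Delta_a$ are the central difference and the five point Laplacian, and
$$\gamma_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\gamma_2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\bar\psi=\psi^{\mathsf T}\gamma_1\gamma_2 .$$
This is the Gross–Neveu model [13] with Wilson fermions, in the Majorana form used in [20].

It is the case $K=0$ of the family
$$\mathcal S_{a,K}(\psi)=\frac{a^2}{2}\sum_{x\in\Lambda_a}\bar\psi\,\mathcal D_a\psi-\sum_{O\in\mathcal B_K}\beta_O\,a^{k(O)}O^a(\psi),\qquad \mathcal D_a:=\gamma_\mu\nabla^K_\mu+\tfrac12a^{2K+1}(-\Delta_a)^{K+1}. \tag{1.2}$$
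Here $\nabla^K_\mu$ is the central difference with order of accuracy $2K+2$. The finite set $\mathcal B_K$ is a basis of the local operators $O$ of dimension $k(O)+2\le K+2$, and $O^a$ is a discretization of $O$. Both are described in Section 2.

An *observable* is a polynomial $F$ in finitely many of the Fourier coefficients $\hat\psi(p)=a^2\sum_xe^{-ipx}\psi(x)$, where $p\in2\pi(\mathbf Z+\frac12)^2$. Its normalized Berezin integral against $e^{-\mathcal S_{a,K}}$ is written $\langle F\rangle_{a,K}$, or $\langle F\rangle_a$ if $K=0$.

Continuum extrapolations in lattice field theory rest on a conjecture of Symanzik [24]; see [25, Section 4] for a review. For an asymptotically free theory it makes three predictions.

1. To each order in $a$, the error is described by insertions of finitely many local operators in the continuum theory. Their coefficients do not depend on the observable and grow at most like a power of $\log(1/a)$.
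2. The leading error is an integer power of $a$ times a power of $\log(1/a)$ determined by one-loop anomalous dimensions.
3. Local corrections to the action remove the error to any prescribed order.

We prove all three for (1.1).

Earlier results are perturbative or concern infinitely many components. Wieczerkowski [26] and Keller [18] constructed improved actions to all orders of perturbation theory, with a momentum cutoff in place of a lattice. Balog, Niedermayer and Weisz [1] computed the logarithmic exponents of the two dimensional sigma model, and Husung, Marquard and Sommer [17] those of Yang–Mills theory. Both computations take the first prediction as their starting point. For the limit $n\to\infty$ see [2], and also [4], which describes Wetzel's improvement of the Gross–Neveu model in that limit.

The continuum Gross–Neveu model was constructed from momentum cutoffs by Gawędzki and Kupiainen [10] and by Feldman, Magnen, Rivasseau and Sénéor [9], and again in [7, 8]. Uniform bounds for the massless model on a torus are in [5, 6]. Benfatto, Falco and Mastropietro [3] treated the continuum limit of Wilson fermions in the Thirring model. We know of no earlier nonperturbative proof of any of the three predictions for a renormalizable, asymptotically free model with finitely many components.

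Our results concern a finite volume and a small renormalized coupling. The smallness condition does not depend on the order of the expansion. We determine the exponent of the logarithm only in the leading term.

Several of our tools are known.

- The convergent tree expansion is that of [21, 23]. As in [12], we regard a fermionic renormalization step as an analytic map on a Banach space.
- Fixing improved actions by conditions at a low scale is an idea of [26]. Operator insertions are defined through the linearized flow, as in [19].
- The tree level fixed point is an analogue of the fixed point action of [16].
- Anomalous dimensions of powers of $\bar\psi\psi$ are computed in [11, 22]. We rederive what we need.
- The proof of Theorem 3.2 combines a triangular system for the coefficients with a stability estimate for the remainder, as is done for finite difference schemes in [14, 15].

Section 2 introduces the renormalization maps and Section 3 states the theorems. Section 4 constructs continuum and lattice trajectories of these maps and proves two estimates for the linearized flow. The theorems are deduced in Section 5.

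We write $\partial\!\!\!/:=\gamma_\mu\partial_\mu$, $G:=\partial\!\!\!/^{\,-1}$ and $\kappa:=\frac12\bar\psi\partial\!\!\!/\psi$. Translation invariant operators are identified with their symbols, and a prime on a map denotes its derivative. Constants $C$ may depend on $n$, $K$ and the objects fixed in Section 2, but never on $a$ or on a scale index. Before Section 5 they do not depend on the small parameters $g$, $\varepsilon$, $s_0$ unless this is indicated.

## 2. Preliminaries and Assumptions

All functionals below are even, have real coefficients, and are invariant under the flavour group $O(n)$ and under
$$\psi(x)\mapsto2^{-1/2}(1+\gamma_1\gamma_2)\psi(-x_2,x_1),\qquad\psi(x)\mapsto i\gamma_2\psi(-x_1,x_2).$$
Analyticity refers to the complexified spaces.

A *local operator of level $k$* is the integral of an invariant polynomial in $\psi$ and its derivatives, each monomial of which has $E\ge2$ fields and $k+2-E/2$ derivatives.

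**Lemma 2.1.** *Bases of the local operators of levels $-1$, $0$ and $1$ are, respectively,*
$$O_m=\int\sigma;\qquad O_z=\int\kappa,\quad O_g=\tfrac12\int\sigma^2;\qquad O_1=\tfrac12\int\bar\psi\Delta\psi,\quad O_2=\int\sigma\kappa,\quad O_3=\int\sigma^3.$$

*Proof.* Use the chiral components $\psi_\pm$, of spin $\pm\frac12$, and the derivatives $\partial_\pm$, of spin $\pm1$. The spin of a monomial of level at most one has modulus at most three. Invariance under quarter turns therefore forces it to vanish.

Invariants of $O(n)$ are generated by scalar products, and $\psi_\pm\cdot\psi_\pm=0$. Up to total derivatives this leaves $\sigma$, $\sigma^2$, $\sigma^3$, $\psi_+\cdot\partial_+\partial_-\psi_-$, the pair $\psi_\pm\cdot\partial_\mp\psi_\pm$, and this pair multiplied by $\sigma$. The reflection selects one combination from each pair. Finally, $\sigma^3\ne0$ because $n\ge3$. ∎

We extend these to bases $\mathcal B_K$ of the operators of level at most $K$. Each $O\in\mathcal B_K$ is given by an invariant density of definite level $k(O)$ and degree $E(O)$. To obtain $O^a$, replace $\partial_\mu$ by $\nabla_\mu^K$ and the integral by a lattice sum. The one exception is $O_z^a$, which is taken to be the first term of (1.2).

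**Assumption 2.2.** The functions $\chi,\eta:\mathbf R^2\to[0,1]$ are radial and of Gevrey class $3/2$. Moreover $\chi=1$ for $|p|\le1$, $\chi=0$ for $|p|\ge2$, $\eta=1$ for $|p|\le2$, and $\eta=0$ for $|p|\ge4$.

The kernel $\check\eta$ and its derivatives then decay like $\exp(-c|x|^{2/3})$, so $c_\eta:=\int e^{\sqrt{|x|}}|\check\eta(x)|\,dx$ is finite.

A functional $V$ is a sequence $(V_E)_{E=2,4,\dots}$ of antisymmetric kernels on the plane. Constant terms are always discarded. With spin and flavour indices included in the variables, set
$$|V_E|:=\sup_{x_1}\int e^{\sqrt{\operatorname{diam}\{x_1,\dots,x_E\}}}\,|V_E(x_1,\dots,x_E)|\,dx_2\cdots dx_E,\qquad\|V\|_h:=\sum_Eh^E|V_E|.$$
The same notation is used for kernels on a lattice.

If $V$ is invariant under $\ell\mathbf Z^2$, restricting $x_1$ to $[0,\ell)^2$ defines a functional $V^\ell$ of antiperiodic fields on the torus of side $\ell$. For a propagator $\Gamma$, let $\Gamma^\ell$ be its antiperiodic kernel, and let $\mu_{\Gamma^\ell}$ be the Gaussian measure with $\int\psi\bar\psi\,d\mu_{\Gamma^\ell}=\Gamma^\ell$. The entries of $\Gamma^\ell$ are scalar products of vectors of length at most $c$, where
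$$c^2\le C\ell^{-2}\sum_{p\in(2\pi/\ell)(\mathbf Z+\frac12)^2}|\Gamma(p)|.$$
We call $c$ a Gram constant.

Let $\Delta^\Gamma_{qq'}$ contract a field of the copy $\psi_q$ with a field of the copy $\psi_{q'}$. It is normalized so that $\mathcal W(\Gamma):=\exp(\frac12\Delta^\Gamma_{11})$ is Gaussian convolution. We use the Brydges–Battle–Federbush formula in the form of [23, Theorem 3]. For each tree $\mathsf T$ on $\{1,\dots,p\}$ it provides a probability measure $P_{\mathsf T}$ on positive semidefinite matrices with unit diagonal, such that
$$\mathcal E(\Gamma,\tilde\Gamma)V:=\sum_{p\ge1}\frac1{p!}\sum_{\mathsf T}\prod_{qq'\in \mathsf T}\Delta^\Gamma_{qq'}\int dP_{\mathsf T}(M)\,e^{\frac12\sum M_{qq'}\Delta^{\tilde\Gamma}_{qq'}}\prod_{q=1}^pV(\psi_q)\Big|_{\psi_q=\psi} \tag{2.1}$$
is the power series of $\log\mu_\Gamma*e^V$ when $\tilde\Gamma=\Gamma$. It will be useful to let the two propagators differ.

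**Lemma 2.3.** *If $\tilde\Gamma$ has Gram constant $c$, the $p$th term of (2.1) has $\|\cdot\|_h$-norm at most $|\Gamma|^{p-1}\|V\|^p_{h+c+2}$. If $V$ is small and invariant under $\ell\mathbf Z^2$, then $\mu_{\Gamma^\ell}*e^{V^\ell}$ is a nonzero multiple of $\exp\big((\mathcal E(\Gamma,\Gamma^\ell)V)^\ell\big)$.*

*Proof.* The contractions outside the tree form a Pfaffian. Its square is a Gram determinant with constant $c$, by [23, Lemma 8], so each contracted field costs a factor $c$. The weight is submultiplicative along the tree.

There are $(p-2)!/\prod(d_q-1)!$ trees with degrees $d_q$. A kernel of degree $E$ therefore contributes $|V_E|$ times
$$\sum_{d=1}^E\frac{E!\,(h+c)^{E-d}}{(E-d)!\,(d-1)!}=E(h+c+1)^{E-1}\le(h+c+2)^E.$$
This gives the bound. For the second claim, apply (2.1) on the torus, write $\Gamma^\ell$ on each tree line as a signed sum of translates of $\Gamma$, and unfold the integrals. The constant term converges by the same estimate. ∎

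Given $L>1$, put
$$G_0:=\chi(p)G,\qquad G_1:=\chi(Lp)G,\qquad H:=G_0-G_1.$$
For $|\lambda|\le2$ and $\ell\ge1$, the kernels $\lambda G_0^\ell$, $\lambda G_1^\ell$ and $\lambda H^\ell$ have a common Gram constant $c_0$ that does not depend on $L$.

**Assumption 2.4.** The numbers $h\ge6c_0+4$ and $L\ge16c_\eta^2$ are fixed.

Let $X$ be the Banach space of functionals with $\|V\|:=\|V\|_h<\infty$ whose kernels have Fourier support in $\{|p_i|\le4\}$. We identify a local operator $O$ with the element $O\circ\eta$ of $X$. Rescaling of space and of the field are given by
$$DV(\psi):=V\big(L^{-1/2}(\eta\psi)(\cdot/L)\big),\qquad S_\lambda V(\psi):=\lambda^{-1}V(\lambda^{1/2}\psi).$$
Since $|(DV)_E|\le c_\eta^EL^{2-E/2}|V_E|$, we have $\|DV\|_{2h}\le L^2\|V\|_{h/2}$. Also $\|S_\lambda\|\le1$ for $0<\lambda\le1$.

We say that $V\in X$ has *period $s$* if it is invariant under $s\mathbf Z^2$. Period $0$ means full translation invariance. If $V$ has period $s<\pi/(4K+8)$, its kernels of degree at most $2K+4$ are translation invariant, because their total momentum cannot reach $2\pi/s$.

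For such $V$ and $-1\le k\le K$, define the local operator $T_kV$ by keeping, for each $E$, the Taylor term of degree $k+2-E/2$ of $\hat V_E$ at zero momentum. Put $T_{\le K}:=\sum_{k\le K}T_k$ and $T_{>K}:=1-T_{\le K}$. These projections are only ever applied to elements of sufficiently small period. The maps $D$ and $R_j^\lambda$ below divide periods by $L$.

**Lemma 2.5.** *The $T_k$ are bounded and $DT_k=T_kD=L^{-k}T_k$. Moreover, for $m\ge0$,*
$$\|D^mT_{>K}V\|\le CL^{-(K+1)m}\|V\|.$$

*Proof.* Taylor coefficients are moments of the kernels, so $T_k$ is bounded. The identity $\eta(p/L)\eta(p)=\eta(p)$ gives the commutation relations. It also shows that $D^m$ contains only one factor $\eta$ per field. Hence $|(D^mV)_E|\le c_\eta^EL^{m(2-E/2)}|V_E|$, which suffices for $E\ge2K+6$.

For $E\le2K+4$ and $m\ge1$, the kernel of $D^mV$ is
$$L^{m(2-E/2)}\iint V_E(0,u_2,\dots,u_E)\prod_{i=1}^E\check\eta(y_i-x-L^{-m}u_i)\,du\,dx,\qquad u_1=0.$$
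Expanding the product in $u$ to degree $K+2-E/2$ gives $D^mT_{\le K}V$. The remainder carries the factor $(L^{-m}|u|)^{K+3-E/2}$. The weight absorbs the power of $|u|$, since rescaling divides its exponent by $L^{m/2}$. ∎

For $j\ge1$ and $\ell=L^j$, define the renormalization maps
$$R_j^\lambda:=D\circ\mathcal W(\lambda G_1^\ell)\circ\mathcal E(H,\lambda H^\ell)\circ\mathcal W(-\lambda G_0^\ell),\qquad R_j:=R_j^1. \tag{2.2}$$
The parameter $\lambda$ counts loops.

At scale $j\ge0$, an element $V$ invariant under $\ell\mathbf Z^2$ represents the finite dimensional Grassmann measure $e^{\mathcal V}d\mu_{G_0^\ell}$, where $\mathcal V:=(\mathcal W(-G_0^\ell)V)^\ell$. For fields $\varphi$ with modes in $|p|\le2$, put
$$Z_j(V,\varphi):=\int e^{\mathcal V(\psi+\varphi)}\,d\mu_{G_0^\ell}(\psi).$$
Suppose that $Z_j(V,0)\neq0$ and that $F$ involves only modes $|p|\le L^j$. Then $\langle F\rangle_{j,V}$ denotes the normalized expectation of $F(L^{j/2}\psi(L^j\cdot))$ in this measure. It is analytic in $V$.

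**Lemma 2.6.** *The following hold on a ball of $X$ that does not depend on $j$.*

(a) *$R_j^\lambda(V)$ is analytic in $V$ and in $|\lambda|<2$, and uniformly bounded in $\|\cdot\|_{2h}$. It equals $DV+O(\|V\|^2)$, and $R_jS_\lambda=S_\lambda R_j^\lambda$ for $0<\lambda\le1$.*

(b) *The map $R^0:=R_j^0$ does not depend on $j$, and $T_kR^0=L^{-k}T_k$.*

(c) *$Z_j(V,L^{-1/2}\varphi(\cdot/L))$ is a nonzero constant multiple of $Z_{j-1}(R_j(V),\varphi)$. Moreover $\langle F\rangle_{j,V}=\langle F\rangle_{j-1,R_j(V)}$ whenever the right side is defined.*

*Proof.* Lemma 2.3 and Assumption 2.4 give the bounds in (a). The linear part is $D$ because $G_1+H-G_0=0$. Counting powers of $\lambda$ in (2.1) gives the last identity.

At $\lambda=0$ only trees remain. Each line of a tree carries a sum of external momenta, and $H$ vanishes near $p=0$. A tree with at least one line therefore has no Taylor coefficients, which proves (b).

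Part (c) follows from Lemma 2.3 and $\mu_{G_0^\ell}=\mu_{G_1^\ell}*\mu_{H^\ell}$. Indeed, $G_1^\ell$ rescales to $G_0^{\ell/L}$, and $H$ vanishes on the modes of $F$. ∎

## 3. Main Results

There is a number $g_*>0$, depending only on $n$ and on the choices in Section 2, such that the following theorems hold for every $g\in(0,g_*]$. The parameter $g$ is the renormalized coupling at the scale of the torus. The corresponding continuum expectation $\langle\cdot\rangle$ is defined after Theorem 4.3. Set
$$\nu_0:=\frac{n-5}{n-2},\qquad\nu:=\max\{0,\nu_0\}.$$

**Theorem 3.1.** *The expectation $\langle\cdot\rangle$ is not Gaussian. For all small $a$ there are real parameters in (1.1), tending to zero with $a$ and satisfying*
$$\beta_g(a)\sim\frac{2\pi}{(n-2)\log(1/a)},$$
*such that the finite limit*
$$B(F):=\lim_{a\to0}\frac{\langle F\rangle_a-\langle F\rangle}{a\log^\nu(1/a)}$$
*exists for every observable $F$. The functional $B$ is not zero.*

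For $n\ge6$ the error is thus not $O(a)$. For $n=8$, the case simulated in [20], it is of order $a\sqrt{\log(1/a)}$. The Richardson combination $2\langle F\rangle_{a/2}-\langle F\rangle_a$ still cancels the leading term.

To describe the higher terms, fix $K\ge1$ and introduce variables $\xi_{k,O}$ for $1\le k\le K$ and $O\in\mathcal B_k$. A multi-index $\alpha$ in these variables has weight $|\alpha|:=\sum k\,\alpha_{k,O}$. Let $\langle F\rangle^{(\alpha)}$ be the coefficient of $\xi^\alpha$ when the continuum theory is perturbed by $\sum\xi_{k,O}O$. These renormalized insertions are constructed in (5.2), and they do not depend on $a$.

**Theorem 3.2.** *Let $K\ge1$ and let the parameters be those of Theorem 3.1. There are $q<\infty$ and real numbers $c_{k,O}(a)=O(\log^q(1/a))$ such that, for every observable $F$,*
$$\langle F\rangle_a=\langle F\rangle+\sum_{0<|\alpha|\le K}a^{|\alpha|}c(a)^\alpha\langle F\rangle^{(\alpha)}+O\big(a^{K+1}\log^q(1/a)\big).$$
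*Neither $q$ nor the $c_{k,O}(a)$ depend on $F$.*

The last theorem says that all these terms can be removed by changing the action.

**Theorem 3.3.** *Let $K\ge1$. There are $q<\infty$ and real parameters $\beta_O(a)\to0$ in (1.2) such that, for every observable $F$,*
$$\langle F\rangle_{a,K}=\langle F\rangle+O\big(a^{K+1}\log^q(1/a)\big).$$

## 4. Auxiliary Results

We shall use repeatedly that the recursion $r_{j-1}=Dr_j+f_j$, for $j_*<j\le M$, is equivalent to
$$\begin{aligned}T_{\le K}r_j&=D^{j_*-j}T_{\le K}r_{j_*}-\sum_{j_*<l\le j}D^{l-1-j}T_{\le K}f_l,\\ T_{>K}r_j&=D^{M-j}T_{>K}r_M+\sum_{j<l\le M}D^{l-1-j}T_{>K}f_l.\end{aligned} \tag{4.1}$$
Here $\|D^{-m}T_{\le K}\|\le CL^{Km}$. When $M=\infty$, the term containing $r_M$ is omitted.

We first examine (2.2) at zero loops and at one loop.

**Lemma 4.1.** *For small $\varepsilon>0$ there is $v\in X$ of period $0$ with*
$$R^0(v)=v,\qquad\|v\|\le C\varepsilon,\qquad T_{\le K}v=\varepsilon O_g\quad\text{for all }K\ge0.$$
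*Put $\mathcal A:=(R^0)'(v)$. There is a linear map $\mathcal J$ from the level one operators to the elements of period $0$, with*
$$L\mathcal A\mathcal J=\mathcal J,\qquad T_{\le1}\mathcal JO=O,\qquad\|\mathcal J\|\le C.$$
*The functional $v$ is the sum of the tree graphs with vertices $\varepsilon O_g$, lines $G-G_0$, and factors $\eta$ on the external legs only. The functional $\mathcal JO$ is the same sum with one additional vertex $O$.*

*Proof.* By Lemma 2.5, the map $v\mapsto\varepsilon O_g+\sum_{m\ge0}D^mT_{>0}(R^0-D)(v)$ is a contraction on a ball of radius $C\varepsilon$. By Lemma 2.6(b), its fixed point satisfies $R^0(v)=v$ and $T_kv=0$ for $k\ne0$. Similarly $\mathcal JO=O+y$, where
$$y=\sum_{m\ge0}(LD)^mT_{>1}L(\mathcal A-D)(O+y),$$
and this is solved by a Neumann series.

The fixed point has no quadratic part. Each of the two equations therefore determines the kernel of degree $E$ from kernels of lower degree. The tree sums solve the same equations, because $(G-G_0)+H=G-G_1$ rescales to $G-G_0$. ∎

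Put $\tau:=(\log L)/2\pi$, $b:=(n-2)\tau$ and $\dot R_j:=\partial_\lambda R_j^\lambda|_{\lambda=0}$.

**Lemma 4.2.** *Up to errors $O(L^{-j/2})$, the coefficient of $x^2O_g$ in $T_0R_j(xO_g)$ is $b$, and $LT_1\dot R_j'(v)\mathcal J$ acts by*
$$O_1\mapsto\tau(n-5)\varepsilon^3O_3,\qquad O_2\mapsto\tau(n-2)\varepsilon O_2+\tau(n-5)\varepsilon^2O_3,\qquad O_3\mapsto3\tau(n-3)\varepsilon O_3.$$

*Proof.* The linear part of $R_j^\lambda$ does not depend on $\lambda$. The first quantity is therefore the coefficient of $\varepsilon^2O_g$ in $T_0\dot R_j(v)$.

Only kernels of degree at most six are needed and $v$ has no quadratic part, so finitely many graphs occur. Comparing a Riemann sum with its integral gives
$$|\Gamma^\ell(x)-\Gamma(x)|\le C(1+|x|)\ell^{-1/2},\qquad\Gamma\in\{G_0,G_1,H\}.$$
The weight absorbs the factor $1+|x|$. At the cost of the stated error we may thus use the propagators of the plane.

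Now insert the tree sums of Lemma 4.1. This produces graphs with one cycle. A line outside the cycle vanishes near zero external momenta, so only pure cycles have Taylor coefficients.

Consider a cycle with $r$ lines and line momenta $k_e=k+q_e$, where the $q_e$ are sums of the external momenta $p$. Let $I(k,p)$ be its integrand with $G$ on every line. The three $\lambda$-dependent factors of (2.2) together give
$$\int\big[m(Lk_1,\dots,Lk_r)-m(k_1,\dots,k_r)\big]I(k,p)\frac{dk}{(2\pi)^2},$$
where
$$m:=\prod_e(1-\chi(k_e))+\sum_e\chi(k_e)\prod_{e'\ne e}(1-\chi(k_{e'})).$$
For $r=1$ we have $m=1$, and the integral vanishes. For $r\ge2$ and small $p$, the function $m$ is $0$ for $|k|\le\frac12$ and $1$ for $|k|\ge3$.

Let $d$ be the degree of the required Taylor coefficient in $p$. Counting dimensions shows that $I$ is homogeneous of degree $d-2$ in $(k,p)$. Write $f_d$ and $I_d$ for the Taylor coefficients of degree $d$ of $mI$ and $I$. Then $I_d$ is homogeneous of degree $-2$, and the required coefficient is
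$$\int\big(L^2f_d(Lk)-f_d(k)\big)\frac{dk}{(2\pi)^2}=\int_{1<|k|<L}I_d(k)\frac{dk}{(2\pi)^2}.$$
We denote this shell integral by square brackets. It does not depend on the routing of the momenta, since a derivative of a function homogeneous of degree $-1$ has zero integral over the shell. In particular, it vanishes for a trace containing at most one factor $G$.

Let $\frac12\int\bar\zeta W\zeta$ be the part of the interaction at $\psi+\zeta$ that is quadratic in $\zeta$. The sum of all cycles is $\frac12\operatorname{Tr}\log(1-GW)$. Put $\Omega:=\psi\bar\psi$, a matrix in spin and flavour. Since $\bar\psi\gamma_\mu\psi=0$,
$$\operatorname{tr}\Omega=-2\sigma,\qquad\Omega^2=2\sigma\Omega,\qquad\Omega\gamma_\mu\Omega=0.$$
For multiplication operators $Y$ and $\tilde Y$, angular averaging gives
$$[\operatorname{Tr}GYG\tilde Y]=-\frac\tau2\sum_\mu\int\operatorname{tr}(\gamma_\mu Y\gamma_\mu\tilde Y). \tag{4.2}$$
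For $Y=y+z\Omega$ and $\tilde Y=\tilde y+\tilde z\Omega$, the right side equals $-2\tau\int\big(ny\tilde y-\sigma(y\tilde z+z\tilde y)\big)$.

The vertex $\varepsilon O_g$ has $W_0=\varepsilon(\sigma+\Omega)$. Hence $-\frac14[\operatorname{Tr}GW_0GW_0]=b\varepsilon^2O_g$, which is the first claim.

A vertex $O_i$ with operator $W_i$ contributes $-\frac12\sum_r[\operatorname{Tr}W_iG(W_0G)^r]$. There are three cases.

For $O_3$ we have $W_3=3\sigma^2+6\sigma\Omega$. Only $r=1$ contributes, and (4.2) gives $\tau(3n-9)\varepsilon O_3$.

For $O_1$ we have $W_1=\partial\!\!\!/^{\,2}$, so $GW_1G=1$ and only $r=3$ contributes. Since $W_0^2=\varepsilon^2(\sigma^2+4\sigma\Omega)$,
$$-\tfrac12[\operatorname{Tr}GW_0^2GW_0]=\tau(n-5)\varepsilon^3O_3. \tag{4.3}$$

For $O_2$ we have $W_2=(\sigma+\Omega)\partial\!\!\!/+\kappa+\psi\bar\phi$, where $\phi:=\partial\!\!\!/\psi$. The first summand cancels one factor $G$. It contributes only at $r=2$, where it gives $\varepsilon^{-1}$ times (4.3). The other two summands contribute only at $r=1$. By (4.2) and $\bar\phi\psi=2\kappa$, they give $\tau(n-1)\varepsilon O_2$ and $-\tau\varepsilon O_2$. ∎

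Next we construct the continuum theory. Set
$$t_j:=\frac1{g^{-1}+bj},\qquad\lambda_j:=\frac{t_j}\varepsilon,\qquad\tilde R_j:=S_{\lambda_{j-1}}^{-1}R_jS_{\lambda_j}=S_{1-bt_j}R_j^{\lambda_j}.$$
We use $\tilde R_j$ only when $t_{j-1}\le\varepsilon^2$, so that $\lambda_j\le t_j^{1/2}\le\varepsilon$. The bound in $\|\cdot\|_{2h}$ from Lemma 2.6(a), together with Lemma 2.6(b), gives
$$\tilde R_j-R^0=O(\lambda_j),\qquad T_k(\tilde R_j-D)=O(\lambda_j) \tag{4.4}$$
on a fixed ball. By Cauchy's estimates the same bounds hold for derivatives.

**Theorem 4.3.** *For small $g$ there is a sequence $(U_j)_{j\ge0}$ of period $0$ with $U_{j-1}=R_j(U_j)$ and $\|U_j\|\le Ct_j$, such that $O_g$ has coefficient $g$ in $T_0U_0$. For every small $\varepsilon$, the functional $u_j:=S_{\lambda_j}^{-1}U_j$ satisfies*
$$\|u_j-v\|\le Ct_j^{1/2}\qquad\text{whenever }t_j\le\varepsilon^2. \tag{4.5}$$

*Proof.* We claim first that
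$$T_0(R_j-D)(xO_g+zO_z)=x^2\big((b+O(L^{-j/2}))O_g+O(1)O_z\big)+O(|x|^3+|z|^3).$$
In a graph of order $xz$ or $z^2$, either a line $H$ carries an external momentum, or both external legs sit at the quartic vertex. In the second case the kernel is constant near zero momentum and has level $-1$. Neither case contributes to $T_0$, so the claim follows from Lemma 4.2.

Seek $U_j=(t_j+x_j)O_g+z_jO_z+y_j$, with $T_0y_j=0$, in the complex unit ball of the norm
$$\sup_j\max\big\{t_j^{-1.5}|x_j|,\ t_j^{-0.9}|z_j|,\ t_j^{-1.7}\|y_j\|\big\}.$$
Since $t_{j-1}=t_j+bt_j^2+O(t_j^3)$, the recursion takes the form
$$\frac{x_{j-1}}{t_{j-1}^2}=\frac{x_j}{t_j^2}+O(t_j^{0.6}+L^{-j/2}),\qquad z_{j-1}=z_j+O(t_j^2),\qquad y_{j-1}=Dy_j+O(t_j^{1.8}),$$
with error terms analytic in $U_j$.

Sum the first equation from $x_0=0$ and the second from $z_\infty=0$. Solve the third by (4.1) with $K=0$, $M=\infty$ and $T_{-1}y_0=0$. The results are $O(t_j^{1.6})$, $O(t_j)$ and $O(t_j^{1.8})$. We have thus defined an analytic map of the unit ball into the ball of radius $Cg^{0.1}$. By Cauchy's estimates it is a contraction on the ball of radius $\frac12$. Its fixed point is real and is the required sequence.

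The bounds just obtained give $T_{\le0}u_j=\varepsilon O_g+O(t_j^{1/2})$. With these components prescribed, consider the equation
$$T_{>0}u_j=\sum_{l>j}D^{l-1-j}T_{>0}(\tilde R_l-D)(u_l).$$
By (4.4), its right side is a contraction on the sequences satisfying (4.5) with a suitable $C$. Multiplied by $S_{\lambda_j}$, the solution is a small bounded sequence whose $T_{>0}$ part obeys the same recursion as $T_{>0}U_j$. By (4.1) there is only one such sequence, and (4.5) follows. ∎

The unit torus has no modes with $|p|\le2$, so $Z_0(U_0,0)=1$. By Lemma 2.6(c), $Z_j(U_j,0)\ne0$ for every $j$, and
$$\langle F\rangle:=\langle F\rangle_{j,U_j}$$
is independent of $j$ once $j$ is large enough.

We now place the lattice theory in the same space.

**Theorem 4.4.** *Let $K\ge0$. Choose $s_0<\pi/(4K+12)$ sufficiently small, then $\varepsilon\le s_0$ sufficiently small, and then any $j_*\ge0$ with $t_{j_*}\le\varepsilon^2$. Define $N$ by $s:=aL^N\in(s_0/L,s_0]$.*

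*For small $a$ there are real parameters in (1.2) and elements $V_j$ of period $aL^j$, for $j_*\le j\le N$, such that $V_{j-1}=R_j(V_j)$ and*
$$\langle F\rangle_{a,K}=\langle F\rangle_{j,V_j}$$
*whenever $F$ involves only modes $|p|\le L^j$. The differences $\delta_j:=S_{\lambda_j}^{-1}(V_j-U_j)$ satisfy*
$$T_{\le K}\delta_{j_*}=0,\qquad\|\delta_j\|\le Cs_0L^{-(K+1/2)(N-j)}. \tag{4.6}$$
*As $a\to0$, all $\beta_O$ tend to zero and $\beta_g\sim t_N$. If $K=0$, then $T_1\delta_N=\frac s2O_1+o(1)$.*

*Proof.* Rescale so that the mesh size is $s$ and the torus has side $\ell=L^N$. Split the free propagator as
$$\mathcal D_s^{-1}=H_s+\chi\big((1-\chi)\partial\!\!\!/+\chi\mathcal D_s\big)^{-1}.$$
The symbol $\mathcal D_s$ is invertible on the Brillouin zone except at $p=0$, and $H_s$ vanishes for $|p|\le1$. Hence $H_s$ is a periodic Gevrey function. Its weighted norm and the Gram constant of $H_s^\ell$ are bounded in terms of $s_0$.

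The Gaussian measure of the second summand is a nonzero multiple of $e^{Q^\ell}\mu_{G_0^\ell}$, where
$$Q:=\Big(-\tfrac12\int\bar\psi(\mathcal D_s-\partial\!\!\!/)\psi\Big)\circ\eta,\qquad\|Q\|\le Cs,\qquad T_{\le K}Q=0.$$
Write $\beta_Os^{k(O)}=\lambda_N^{E(O)/2-1}\theta_O$, and identify $\theta$ with $\sum\theta_OO\in X$. Integrating out the field with propagator $H_s$ leaves the measure represented at scale $N$ by $V_N=S_{\lambda_N}\Phi(\theta)$, where
$$\Phi(\theta):=Q+\mathcal W(\lambda_NG_0^\ell)\Big[\Big(\mathcal E(H_s,\lambda_NH_s^\ell)\sum_O\theta_OO^s\Big)\circ\eta\Big].$$
This integration does not affect the modes $|p|\le1$.

We have $\|O^s\circ\eta-O\|\le Cs$. Lemma 2.3 therefore gives $\Phi(\theta)=Q+\theta+\Psi(\theta)$ for small $\theta$, with
$$\Psi(0)=0,\qquad\|\Psi'(\theta)\|\le Cs_0+C_{s_0}(\|\theta\|+\lambda_N).$$
Choose $\varepsilon$ so small that $\|\Psi'(\theta)\|\le Cs_0$ for $\|\theta\|\le\varepsilon^{1/2}$. For $\|x\|\le C\varepsilon$, the equation $T_{\le K}\Phi(\theta)=x$ then has a $2$-Lipschitz solution $\theta(x)$.

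It remains to solve $\delta_{j-1}=D\delta_j+f_j$, where
$$f_j:=(\tilde R_j-D)(u_j+\delta_j)-(\tilde R_j-D)(u_j),$$
subject to
$$T_{\le K}\delta_{j_*}=0,\qquad T_{>K}\delta_N=T_{>K}\big(Q-u_N+\Psi(\theta(x))\big),\qquad x:=T_{\le K}(u_N+\delta_N).$$
Regard (4.1) as a map on the sequences of periods $aL^j$ that satisfy
$$\|\delta_j\|\le C_1s_0L^{-(K+1/2)(N-j)},\qquad\|T_{\le K}\delta_N\|\le\varepsilon.$$
With these weights the sums in (4.1) converge geometrically. The Lipschitz constants of $f_j$ and of the boundary term are at most $C(1+C_1)s_0$, and the boundary term itself is at most $Cs_0$.

By the second bound in (4.4), the new value of $T_{\le K}\delta_N$ is bounded by
$$C\sum_{l\le N}L^{-(N-l)/2}\lambda_l\le C\lambda_N,$$
which is less than $\varepsilon$ for small $a$. For $C_1$ large and $s_0$ small, the map is thus a contraction of this set into itself. This proves (4.6).

Since $V_{j_*}\to U_{j_*}$, none of the partition functions vanishes for small $a$. Lemma 2.6(c) now gives the identity for $\langle F\rangle_{a,K}$.

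Finally, trees containing a line $H_s$ have no Taylor coefficients, so
$$T_k\Phi(\theta)=T_k\Big(Q+\sum_O\theta_O\,O^s\circ\eta\Big)+o(1),\qquad k\le K+1.$$
Here $O_g^s\circ\eta=O_g$, and $x\to\varepsilon O_g$ by (4.5). Hence $\theta\to\varepsilon O_g$, which gives the claims about $\beta$. For $K=0$ we also have $T_1Q=\frac s2O_1$ and $T_1u_N\to0$. ∎

The first estimate for the linearized flow applies at every level, and loses powers of the scale index. Put $A_j:=R_j'(U_j)$, so that $\|A_j-D\|\le C/j$.

**Lemma 4.5.** *Let $K\ge0$, and let $\omega_j$ be either $L^{Kj}j^q$ or $L^{(K+1)j}j^{-q}$. Take $q$ large in terms of $K$, and then $j_*$ large in terms of $K$ and $q$. The problem*
$$r_{j-1}=A_jr_j+f_j\quad(j_*<j\le M),\qquad T_{\le K}r_{j_*}=x,\qquad T_{>K}r_M=y$$
*has exactly one solution, and*
$$\sup_j\frac{\|r_j\|}{\omega_j}\le C_{q,j_*}\Big(\|x\|+\frac{\|y\|}{\omega_M}+\sup_j\frac{j\|f_j\|}{\omega_j}\Big).$$
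*The same holds for $M=\infty$, without $y$, among sequences that are $O(\omega_j)$.*

*Proof.* Apply (4.1) with the source $(A_j-D)r_j+f_j$. In the weighted norm, the operator acting on $r$ is bounded by
$$C\sup_j\Big(\sum_{j_*<l\le j}L^{K(j-l)}\frac{\omega_l}{l\,\omega_j}+\sum_{l>j}L^{-(K+1)(l-j)}\frac{\omega_l}{l\,\omega_j}\Big).$$
For the first weight the two sums are at most $1/q+1/j_*$ and $C_q/j_*$. For the second they are at most $C_q/j_*$ and $1/q$. The operator norm is therefore below $\frac12$. The same sums bound the contribution of $f$, and Lemma 2.5 bounds those of $x$ and $y$. ∎

The second estimate concerns level one, and loses nothing. Use the basis $e_i:=\varepsilon^{i-1}O_i$, and let $P$ be the projection with $Pe_1=Pe_2=Pe_3=e_3$. Put
$$\Pi_{j,M}:=\prod_{j<l\le M}(1+b\nu_0t_lP).$$
Since $t_{l-1}/t_l=1+bt_l+O(t_l^2)$,
$$\Pi_{j,M}=1-P+(t_j/t_M)^{\nu_0}\big(1+O(t_j)\big)P. \tag{4.7}$$

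**Lemma 4.6.** *Let $s_0$, then $\varepsilon$, and then $g\le\varepsilon^2$ be sufficiently small. Let $d_0,\dots,d_M$ have periods at most $s_0$, and suppose that $T_{\le0}d_0=0$ and $d_{j-1}=(\tilde R_j'(u_j)+E_j)d_j$, where*
$$\|E_j\|\le Cs_0L^{-(M-j)/2},\qquad\|T_1E_j\|\le C\lambda_jL^{-(M-j)/2}.$$
*Then, with $w_j:=(t_j/t_M)^\nu$,*
$$\big\|L^{M-j}d_j-\mathcal J\Pi_{j,M}T_1d_M\big\|\le C_\varepsilon w_j\big(t_j^{1/2}+L^{-(M-j)/2}\big)\|d_M\|.$$
*In particular, $\|d_j\|\le C_\varepsilon L^{j-M}w_j\|d_M\|$.*

*Proof.* Set
$$\hat d_j:=L^{M-j}d_j,\qquad y_j:=T_1\hat d_j,\qquad\rho_j:=\hat d_j-\mathcal Jy_j,$$
$$\mu:=\max_j\|\hat d_j\|/w_j,\qquad\vartheta_j:=t_j^{1/2}+s_0L^{-(M-j)/2}.$$
By (4.4) and (4.5), $\tilde R_j'(u_j)+E_j=\mathcal A+O(\vartheta_j)$. Since $L\mathcal A\mathcal J=\mathcal J$ and $LT_1\mathcal A=T_1$,
$$\rho_{j-1}=LD\rho_j+O\big(\varepsilon\|\rho_j\|+\mu\vartheta_jw_j\big),\qquad T_1\rho_j=0,\qquad T_{\le0}\rho_0=0.$$
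Both $(LD)^mT_{>1}$ and $(LD)^{-m}T_{\le0}$ are $O(L^{-m})$. Summing as in (4.1) gives
$$\|\rho_j\|\le CL^{j-M}\|d_M\|+C\sum_lL^{-|j-l|}\big(\varepsilon\|\rho_l\|+\mu\vartheta_lw_l\big).$$
Now $\vartheta_lw_l\le C(1+|j-l|)L^{|j-l|/2}\vartheta_jw_j$. The term containing $\varepsilon$ can therefore be absorbed, and
$$\|\rho_j\|\le CL^{-(M-j)/2}\|d_M\|+C\mu\vartheta_jw_j. \tag{4.8}$$

To find the recursion for $y_j$, expand $\tilde R_j=S_{1-bt_j}R_j^{\lambda_j}$ to first order in $t_j$. By Lemma 4.2, the first order term in the basis $(e_i)$ is
$$\tau t_j\left[\begin{pmatrix}0&0&0\\0&n-2&0\\n-5&n-5&3(n-3)\end{pmatrix}-(n-2)\begin{pmatrix}0&0&0\\0&1&0\\0&0&2\end{pmatrix}\right]=b\nu_0t_jP.$$
The second matrix comes from $S_{1-bt_j}$. Using (4.5), (4.8), the bound on $T_1E_j$ and $\|d_M\|\le\mu$, we obtain
$$\|y_{j-1}-(1+b\nu_0t_jP)y_j\|\le C_\varepsilon\mu\,t_jw_j\big(t_j^{1/2}+L^{-j/2}+L^{-(M-j)/2}\big).$$
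By (4.7), $\|\Pi_{j,l}\|\le C_\varepsilon w_j/w_l$. Also $\sum_{l>j}t_l^{3/2}\le Ct_j^{1/2}$. Variation of constants then yields
$$\|y_j-\Pi_{j,M}y_M\|\le C_\varepsilon\mu\,w_jt_j^{1/2}. \tag{4.9}$$

Together, (4.8) and (4.9) give
$$\mu\le C_\varepsilon\|d_M\|+(Cs_0+C_\varepsilon g^{1/2})\mu.$$
The parameters were chosen so that the last bracket is below $\frac12$. Hence $\mu\le C_\varepsilon\|d_M\|$, and we substitute this into (4.8) and (4.9). ∎

## 5. Proof of Main Results

Fix $s_0$, $\varepsilon$ and $g_*\le\varepsilon^2$ so that Theorem 4.3 and Lemma 4.6 apply, and so that Theorem 4.4 applies with $K=0$ and $j_*=0$. This determines the parameters in (1.1). Their stated asymptotics follow from $t_N\sim1/(bN)$ and $N\log L\sim\log(1/a)$. From now on constants may depend on all the fixed parameters.

*Proof of Theorem 3.1.* The differences $\delta_j$ satisfy the recursion of Lemma 4.6 with $M=N$ and
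$$E_j=\int_0^1\big(\tilde R_j'(u_j+r\delta_j)-\tilde R_j'(u_j)\big)\,dr.$$
The required bounds on $E_j$ follow from (4.4) and (4.6). Put $d_j^a:=t_N^\nu\delta_j/a$. Recall that $T_1\delta_N=\frac s2e_1+o(1)$ and $sL^{-N}=a$. Lemma 4.6 and (4.7) give
$$\limsup_{a\to0}\big\|L^{-j}t_j^{-\nu}d_j^a-\tfrac12\mathcal Jy_*\big\|\le Ct_j^{1/2},\qquad y_*:=\begin{cases}e_1-e_3,&n=3,4,\\e_1,&n=5,\\e_3,&n\ge6.\end{cases} \tag{5.1}$$

We show next that $d_j^a$ converges. Fix $M$. Since $\|\tilde R_j'(u_j)-D\|\le C\varepsilon$, formula (4.1) with the weights $L^{j/2}$ shows that the problem
$$d_{j-1}=\tilde R_j'(u_j)d_j+f_j\quad(1\le j\le M),\qquad T_{\le0}d_0=0,\qquad T_{>0}d_M=y$$
has a unique solution, which depends boundedly on $f$ and $y$. When $f=0$ we have $\|d_M\|\le C\|y\|$, with $C$ independent of $M$.

Let $d^{[M]}$ be the solution with $f=0$ and $y=\frac12L^Mt_M^\nu\mathcal Jy_*$. The sequence $d^a$ solves the same recursion with a source that is $O(aN^\nu)$ for fixed $M$. Up to $o(1)$, the difference $d^a-d^{[M]}$ is therefore a solution with $f=0$. Applying (5.1) at the scale $M$, and then Lemma 4.6 with $E_j=0$, gives
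$$\limsup_{a\to0}\|d_j^a-d_j^{[M]}\|\le CL^jt_j^\nu\,t_M^{1/2}.$$
As $M$ is arbitrary, $d_j^a$ is a Cauchy family. Its limit $d_j$ has period $0$.

Put $\dot U_j:=S_{\lambda_j}d_j$. Then $V_j=U_j+at_N^{-\nu}(\dot U_j+o(1))$. Hence $B(F)$ exists. It equals $((n-2)/2\pi)^\nu$ times the derivative of $V\mapsto\langle F\rangle_{j,V}$ at $U_j$ in the direction $\dot U_j$.

Suppose that $B=0$. If $\varphi$ has modes in $|p|\le1$, a shift of variables shows that $Z_{j+1}(V,\varphi)/Z_{j+1}(V,0)$ is the expectation of
$$\exp\int\big(\bar\varphi\partial\!\!\!/\psi-\tfrac12\bar\varphi\partial\!\!\!/\varphi\big).$$
By Lemma 2.6(c), the coefficients of $Z_j(V_j,\varphi)/Z_j(V_j,0)$, for $\varphi$ with modes in $|p|\le2$, are thus expectations of observables. Consequently the derivative of $Z_j(\cdot,\varphi)$ at $U_j$ in the direction $\dot U_j$ is a constant multiple of $Z_j(U_j,\varphi)$.

Gaussian convolution is invertible on a finite Grassmann algebra, so $\dot U_j^{\,\ell}$ vanishes on all such fields. The Fourier kernels of $d_j$ then vanish at all momenta in $2\pi L^{-j}(\mathbf Z+\frac12)^2$ with $|p_i|\le2$ and $\sum p_i=0$. These points become dense as $j\to\infty$. By (5.1), the Fourier kernels of $\mathcal Jy_*$ vanish near the origin. This contradicts $T_1\mathcal Jy_*=y_*\ne0$.

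Likewise, if $\langle\cdot\rangle$ were Gaussian, then $Z_j(U_j,\cdot)$ would be the exponential of a quadratic polynomial, and $U_j^\ell$ would be quadratic on the same fields. By (4.5), the quartic kernel of $v$ would vanish near the origin, contrary to $T_0v=\varepsilon O_g$. ∎

**Remark 5.1.** First order changes of the renormalized mass, coupling and field normalization correspond to solutions of $r_{j-1}=A_jr_j$ of polynomial growth. These are the solutions given by Lemma 4.5 with $K=0$, $M=\infty$ and the first weight. Subtracting one of them from $\dot U_j$ does not change the limit of any kernel of $L^{-j}t_j^{-\nu}d_j$. The argument above therefore shows that $B$ is not the response to any such change.

We turn to the insertions in Theorem 3.2. Fix $K\ge1$. We look for a formal series
$$U_j(\xi)=U_j+\sum_{0<|\alpha|\le K}\xi^\alpha U_j^\alpha$$
that solves $U_{j-1}(\xi)=R_j(U_j(\xi))$ up to weight $K$. Comparing coefficients and adding normalization conditions gives the triangular system
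$$U_{j-1}^\alpha=A_jU_j^\alpha+f_j^\alpha,\qquad T_{\le|\alpha|}U_{j_*}^\alpha=\begin{cases}O,&\text{if }\xi^\alpha=\xi_{k,O},\\0,&\text{otherwise.}\end{cases} \tag{5.2}$$
Here $f_j^\alpha$ is a finite sum of derivatives of $R_j$ at $U_j$, of order at least two, applied to coefficients whose multi-indices add up to $\alpha$.

Choose $q_0\ge1$ and then $j_*$ so large that Lemma 4.5 applies at all levels up to $K$, with each of the exponents $q_0,3q_0,\dots,(2K-1)q_0$. We claim that (5.2) has a unique solution of period $0$ with
$$\|U_j^\alpha\|\le CL^{|\alpha|j}j^{(2|\alpha|-1)q_0},\qquad j\ge j_*. \tag{5.3}$$
If this holds at lower weights, then $\|f_j^\alpha\|\le CL^{|\alpha|j}j^{(2|\alpha|-2)q_0}$. Lemma 4.5, at level $|\alpha|$ with the first weight and $M=\infty$, completes the induction.

Define $\langle F\rangle^{(\alpha)}$ as the coefficient of $\xi^\alpha$ in $\langle F\rangle_{j,U_j(\xi)}$. By Lemma 2.6(c), it does not depend on $j$ once $j$ is large enough.

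*Proof of Theorem 3.2.* Let $M\le N$ be the largest index with $aL^M<\pi/(4K+8)$. Then $aL^M$ is bounded below. Write $\lesssim$ for an inequality up to a factor $CN^C$.

By induction on $k$ we choose numbers $\xi_{k,O}$ with $|\xi_{k,O}|\lesssim a^k$, such that the remainders
$$r_j^k:=V_j-U_j-\sum_{0<|\alpha|\le k}\xi^\alpha U_j^\alpha$$
satisfy
$$\|r_j^k\|\lesssim(aL^j)^{k+1},\qquad j_*\le j\le M. \tag{5.4}$$
For $k=0$ this follows from Lemma 4.6 and $\|V_j-U_j\|\le\|\delta_j\|$.

Assume (5.4) for $k-1$, and define the $\xi_{k,O}$ by
$$\sum_{O\in\mathcal B_k}\xi_{k,O}O:=T_{\le k}r_{j_*}^{k-1}.$$
Then $|\xi_{k,O}|\lesssim a^k$, and the normalization in (5.2) gives $T_{\le k}r_{j_*}^k=0$. By (5.3), $\|\xi^\alpha U_j^\alpha\|\lesssim(aL^j)^{|\alpha|}$ for $|\alpha|\le k$. In particular, $\|r_M^k\|\lesssim1$.

By (4.6), $V_j$ stays well inside the ball of analyticity of $R_j$. Expand $R_j(V_j)$ about $U_j$ to order $k$. The remainder is $\lesssim(aL^j)^{k+1}$. In the terms of order at least two, substitute
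$$V_j-U_j=\sum_{0<|\alpha|<k}\xi^\alpha U_j^\alpha+r_j^{k-1}.$$
The products of weight at most $k$ sum to $\sum_{|\alpha|\le k}\xi^\alpha f_j^\alpha$. All other products are $\lesssim(aL^j)^{k+1}$. Subtracting (5.2) gives
$$r_{j-1}^k=A_jr_j^k+f_j,\qquad\|f_j\|\lesssim(aL^j)^{k+1}.$$
Lemma 4.5, at level $k$ with the second weight, now gives (5.4).

Finally, set $c_{k,O}(a):=a^{-k}\xi_{k,O}$. Given $F$, fix a large $j\ge j_*$ and expand the analytic function $V\mapsto\langle F\rangle_{j,V}$ about $U_j$. The theorem follows from (5.4) with $k=K$ and from $N\le C\log(1/a)$. ∎

*Proof of Theorem 3.3.* Apply Theorem 4.4 at level $K$. This requires new values of $s_0$ and $\varepsilon$, but it does not change the sequence $U_j$. The condition $t_{j_*}\le\varepsilon^2$ is met by taking $j_*$ large, so no further restriction on $g$ is needed. We also take $j_*$ large enough for Lemma 4.5.

Put $r_j:=V_j-U_j$. By (4.6), $T_{\le K}r_{j_*}=0$ and $\|r_j\|\le C(aL^j)^{K+1/2}$. Hence
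$$r_{j-1}=A_jr_j+f_j,\qquad\|f_j\|\le C\|r_j\|^2\le C(aL^j)^{K+1}.$$
Lemma 4.5, with the second weight and $M=N$, gives $\|r_j\|\le CN^{C}(aL^j)^{K+1}$. For a given $F$, fix a large $j$ and use $\langle F\rangle_{a,K}=\langle F\rangle_{j,V_j}$ together with the analyticity of $V\mapsto\langle F\rangle_{j,V}$. ∎
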